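\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\kk}{\boldsymbol k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\RV}{\mathrm{RV}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{theoremA}{Theorem A}
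\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}

\title[Maximal Discrete Hardy Fields]{Maximal Discrete Hardy Fields and the Shift Automorphism of Transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every maximal discrete Hardy field is elementarily equivalent to the field of transseries with its automorphism $f(x)\mapsto f(x+1)$. Thus a system of algebraic difference equations and inequalities has a non-oscillating solution in real sequences if and only if it has a solution in transseries. For systems defined over $\Q$ this is decidable.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Let $\cS$ be the ring of germs at infinity of real sequences, with the shift automorphism $\sigma$ given by $(\sigma f)(n)=f(n+1)$, and let $x$ be the germ of $n\mapsto n$. A \emph{discrete Hardy field} is a subfield $H$ of $\cS$ such that $\sigma(H)=H$ and each nonzero element of $H$ is eventually positive or eventually negative. Such fields were introduced by Boshernitzan~\cite{Bo}. Germs $y_1,\dots,y_m$ lie in a common discrete Hardy field exactly when the tuple $(y_1,\dots,y_m)$ is \emph{non-oscillating}: for every real polynomial $P$, the sequence
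\[
P\big(n,\ y_1(n),\dots,y_1(n+r),\ \dots,\ y_m(n),\dots,y_m(n+r)\big)
\]
has eventually constant sign. By Zorn's Lemma each discrete Hardy field is contained in a maximal one. Every maximal one contains $\R(x)$, the harmonic numbers, and $n!$.

On the formal side we have the field $\T$ of transseries~\cite{ADH}, with the automorphism $f(x)\mapsto f(x+1)$, which we also call $\sigma$. Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADHaut} determined the group of strong automorphisms of the differential field $\T$, to which $\sigma$ belongs. They proved that $\sigma-1$ is surjective, and deduced that no other strong automorphism than the identity fixes $x$ and commutes with $\sigma$. In particular $\sigma$ is not definable over $\R(x)$ in the differential field $\T$. Their theorem~\cite{ADHmax} that all maximal Hardy fields are elementarily equivalent to this differential field therefore does not cover recurrences. Our main result is the corresponding theorem for $\sigma$.

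\begin{theoremA}
Every maximal discrete Hardy field is elementarily equivalent to $(\T,\sigma)$, as an ordered difference field with names for the elements of $\R(x)$.
\end{theoremA}

\noindent
Discrete Hardy fields need not resemble ordinary ones. For example, if $F_n$ is the $n$th Fibonacci number, then $e^{F_n}$ is non-oscillating, but its logarithm lies in no discrete Hardy field, since $F_{n+1}^2-F_nF_{n+2}=(-1)^n$. At polynomial scale, however, the two notions agree. Call a germ \emph{moderate} if it is $O(x^N)$ for some $N$, and \emph{negligible} if it is $O(x^{-N})$ for all $N$.

\begin{theoremB}
For each maximal discrete Hardy field $H$ there is a maximal Hardy field $M$ with the following property. A moderate germ $y\in\cS$ differs negligibly from an element of $H$ if and only if for every $N$ there is an $f\in M$ with $y(n)=f(n)+O(n^{-N})$.
\end{theoremB}

\noindent
By a \emph{system} in unknowns $y=(y_1,\dots,y_m)$ we mean a finite set of conditions
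\[
P(y)=0,\qquad P(y)>0,\qquad P(y)=O\big(Q(y)\big),\qquad P(y)=o\big(Q(y)\big),
\]
where $P$ and $Q$ are polynomials in the $\sigma^j y_i$ over $\R(x)$.

\begin{corC}
For any system, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] it has a solution in $\T$;
\item[\rm(ii)] it has a non-oscillating solution in $\cS$;
\item[\rm(iii)] every discrete Hardy field extends to one in which it has a solution.
\end{enumerate}
\end{corC}

\begin{corD}
There is an algorithm that decides whether a given system with coefficients in $\Q(x)$ has a non-oscillating solution.
\end{corD}

\noindent
Passing from formal to actual solutions of difference equations is a classical problem. The linear case goes back to Birkhoff and Trjitzinsky~\cite{BT}, and classes of nonlinear analytic systems are treated in \cite{HS,Im,Br}. Corollary~C needs no hypothesis on the system and also works in the opposite direction. Unlike those results, it yields sequences and not analytic functions, and it controls finitely many asymptotic conditions at a time. We do not treat equations that involve both the shift and the derivation.

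We rely on two major results, stated as Facts~\ref{fact:ADH} and~\ref{fact:DO}. One is the main theorem of~\cite{ADHmax}. The other is the relative quantifier elimination of Durhan and Onay~\cite{DO} for valued fields with an automorphism. They applied it to $(\T,\sigma)$, and this is the closest earlier work on the formal side. Adjoining a zero of an equation of least complexity is Kaplansky's method~\cite{Ka}, used for Hardy fields by van der Hoeven~\cite{vdH}. The use of indefinite quadratic forms in Section~\ref{sec:rec} comes from the theory of dichotomies~\cite{Co}. The coarsening in Section~\ref{sec:proof} imitates the usual proof of the Ax--Kochen--Ershov theorem in mixed characteristic.

\subsection*{Organization}
Section~\ref{sec:prelim} has preliminaries, and Section~\ref{sec:lin} solves linear equations in $\T$ with bounds. Section~\ref{sec:mod} approximates a discrete Hardy field by an ordinary one. Section~\ref{sec:rec} contains the analytic estimates and the proof of Theorem~B. Section~\ref{sec:hensel} establishes a Hensel property shared by $\T$ and the maximal discrete Hardy fields, and Section~\ref{sec:mult} compares their multiplicative groups. Section~\ref{sec:proof} proves Theorem~A and Corollaries~C and~D.

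\subsection*{Notations and terminology}
We let $i,j,k,m,n,r,N$ range over $\N=\{0,1,\dots\}$ and put $\Delta:=\sigma-1$. Inequalities between germs are meant eventually. For germs and for transseries, $f\preceq g$ means $f=O(g)$ and $f\prec g$ means $f=o(g)$; the relations $\asymp$ and $\sim$ are as usual. Limits are taken in $[-\infty,\infty]$, and the limit of a transseries is its standard part.

In a difference field $K$, the map $\sigma$ is an automorphism. For $P\in K[Y_0,\dots,Y_r]$ we put $P(y):=P(y,\sigma y,\dots,\sigma^ry)$ and $P_j:=\partial P/\partial Y_j$. The polynomial $P(a+\fm Y)$ is obtained by substituting $\sigma^j(a)+\sigma^j(\fm)Y_j$ for $Y_j$. If $K$ is ordered, $L=\sum_{j\le r}c_j\sigma^j\neq0$, and $\fm\in K^>$, then
\[
|L|_\fm\ :=\ \max_j|c_j|\,\sigma^j(\fm).
\]
The map $\fm\mapsto|L|_\fm$ is an increasing bijection of $K^>$, with inverse given by $\fn\mapsto\min\{\sigma^{-j}(\fn/|c_j|):c_j\ne0\}$. In the fields considered below, $|L|_{x^s\fm}\asymp x^s|L|_\fm$ for $s\in\Z$.

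\section{Preliminaries}\label{sec:prelim}

\subsection*{Germs of sequences}
A germ $f\in\cS$ is \emph{signed} if $f>0$ or $f<0$. An \emph{ordered subfield} of $\cS$ is a subfield whose nonzero elements are signed. Any subring whose nonzero elements are signed generates such a field. Let $F$ be an ordered subfield. By Tarski's theorem, the germs $\varphi(f_1,\dots,f_m)$ with $f_i\in F$ and $\varphi$ semialgebraic over $\Q$ form a real closed ordered subfield $F^\rc$, algebraic over $F$. It contains every ordered subfield that is an algebraic extension of $F$, and $\sigma(F^\rc)=\sigma(F)^\rc$. The first lemma is of a kind familiar from~\cite{Bo}.

\begin{lemma}\label{lem:sum}
Let $H$ be a maximal discrete Hardy field. Then $H$ is real closed. If $y\in\cS$ satisfies $\Delta y\in H$, or $y>0$ and $\sigma y/y\in H$, then $y\in H$. In particular $H\supseteq\R(x)$.
\end{lemma}

\begin{proof}
Maximality gives $H=H^\rc$. In the first case $y-g$ is eventually monotone for each $g\in H$, and in the second case so is $y/g$ for each $g\in H^>$. Hence if $y\notin H$, then all $y-g$ with $g\in H$ are signed. Factoring over $H$ shows that all nonzero polynomials in $y$ are signed. So $H(y)$ is a discrete Hardy field, a contradiction.
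\end{proof}

\begin{lemma}\label{lem:ext}
Let $H$ be a discrete Hardy field and $y\in\cS$. Then $y$ lies in a discrete Hardy field containing $H$ if one of the following holds:
\begin{enumerate}
\item[\rm(i)] $Q(y)$ is signed for all $r$ and all nonzero $Q\in H[Y_0,\dots,Y_r]$;
\item[\rm(ii)] $P(y)=0$ for some $P\in H[Y_0,\dots,Y_r]$ of degree $d\ge1$ in $Y_r$, and $Q(y)$ is signed for all nonzero $Q\in H[Y_0,\dots,Y_r]$ of degree $<d$ in $Y_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), adjoin all $\sigma^sy$ with $s\in\Z$. In case (ii), $F:=H(y,\dots,\sigma^{r-1}y)$ is an ordered subfield. Division by $P$ shows that the nonzero elements of $F[\sigma^ry]$ are signed, so $\sigma^ry\in F^\rc$. Hence $\sigma(F^\rc)\subseteq F^\rc$. These two real closed fields have the same finite transcendence degree over $H$, so they are equal.
\end{proof}

\subsection*{Moderate germs}
Let $\cM$ be the ring of moderate germs, $\cN$ its ideal of negligible germs, and $f\mapsto\dot f$ the residue map $\cM\to\cM/\cN$. The sets $\{\xi:\xi\preceq x^{-N}\}$ define a ring topology on $\cM/\cN$. It is complete: if $f_{k+1}-f_k\preceq x^{-k}$ for all $k$, then $n\mapsto f_{k(n)}(n)$ represents the limit when $k(n)$ tends to infinity slowly enough.

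For an ordered subfield $F\supseteq\R(x)$ of $\cS$, let $\dot F$ be the image of $F\cap\cM$ in $\cM/\cN$, and let $\widehat F$ be its closure. Every representative of a nonzero element of $\widehat F$ is asymptotic to a non-negligible element of $F$, and so is signed. Hence $\widehat F$ is an ordered field. We view Hardy fields as ordered subfields of $\cS$ by restriction to $\N$. Theorem~B then says that $\dot H=\widehat M$.

\subsection*{Transseries and Hardy fields}
We use the notation of \cite[Section~2]{ADHaut}. Thus $\ell_0=x$, $\ell_{n+1}=\log\ell_n$, and $\T$ is the directed union of the Hahn fields $E_{m,n}=\R[[G_{m,n}]]$ with $m\ge n$. For such $m,n$, the group $G_{m,n}$ is divisible and contains $\ell_0,\dots,\ell_n$. Each of its elements $\fn\succ1$ dominates all powers of $\ell_{n+1}$, and $G_{m,n}\cup\{\ell_{n+1}\}\subseteq G_{m+1,n+1}$. The derivation $\partial$ and the maps $\sigma^{\pm1}$ are strongly linear and map $E_{m,n}$ into itself \cite[Section~2, Lemma~6.17]{ADHaut}. The fixed field of $\sigma$ is $\R$ \cite[Corollary~6.6]{ADHaut}.

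Let $f\in\T^\times$ and $s\in\Z$. If $f\preceq x^s$, then $f'\preceq x^{s-1}$, and for $j\in\Z$,
\begin{equation}\label{eq:taylor}
\sigma^jf-\sum_{k<N}\frac{j^k}{k!}f^{(k)}\ \preceq\ x^{s-N}.
\end{equation}
If $\log|f|\prec x$, then $\sigma f\sim f$; if moreover $f\not\asymp1$, then $\Delta f\sim f'$ and $\log|f'|\prec x$. To obtain these statements, apply the Taylor formula \cite[Proposition~2.25]{ADHaut} to the flat part of $f$. The rest of $f$ is smaller than all flat monomials, and this persists under $\partial$ and $\sigma^{\pm1}$. If $\log|f|\succ x$, then $\sigma f\succ f$ when $f\succ1$, and $\sigma f\prec f$ when $f\prec1$ \cite[Corollary~2.10]{ADHaut}.

By Taylor's theorem, \eqref{eq:taylor} also holds for $f\preceq x^s$ in a Hardy field $M\supseteq\R(x)$. Hence $\widehat M$ is an ordered difference field.

\begin{fact}[\cite{ADHmax}, {\cite[Chapter~16]{ADH}}]\label{fact:ADH}
Every maximal Hardy field is elementarily equivalent to $\T$, as an ordered differential field with names for the elements of $\R(x)$. The theory of the ordered differential field $\T$ is decidable.
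\end{fact}

\noindent
In both fields $\preceq$ is definable from the constant field and the ordering.

\subsection*{Valued difference fields}
Let $K$ be a difference field with a valuation ring $V=\sigma(V)$. Let $\fv$ be the maximal ideal of $V$, and suppose $\kk=V/\fv$ has characteristic zero. The structure $\RV$ consists of the group $K^\times/(1+\fv)$ with its automorphism $\sigma$, the ordering of its quotient $K^\times/V^\times$, and the field structure on $\kk$, where $\kk^\times\subseteq\RV$. Consider this condition:

\begin{itemize}
\item[(V)] Let $P\in K[Y_0,\dots,Y_r]$ and $c_j:=P_j(0)$. Suppose that $P(0)=1$, the $c_j$ lie in $V$ but not all in $\fv$, and $P_j\in c_j(1+\fv[Y_0,\dots,Y_r])$ for all $j$. Then $P$ has a zero in $V$.
\end{itemize}

\noindent
It implies that $K$ is $\sigma$-henselian in the sense of \cite{DO}. Indeed, if $(P,a)$ is in $\sigma$-Hensel configuration and $\fm$ has the associated value, then $P(a+\fm Y)/P(a)$ is as in (V), and its zeros in $V$ are units. Condition (V) also implies that all nonzero linear difference operators over $\kk$ are surjective. The relative quantifier elimination of \cite{DO} thus gives:

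\begin{fact}[Durhan--Onay]\label{fact:DO}
Suppose two valued difference fields of residue characteristic zero satisfy \textup{(V)}, and $\sigma$ has infinite order on their residue fields. Let $F$ be a common valued difference subfield. If their $\RV$-structures are elementarily equivalent over the image of $F^\times$, then they are elementarily equivalent over $F$.
\end{fact}

\section{Linear Equations in $\T$}\label{sec:lin}

\noindent
Fix $m\ge n$ and put $G:=G_{m,n}$, $E:=E_{m,n}$, $\ell:=\ell_{n+1}$. To keep transfinite iterations inside $\T$ we work in the ring
\[
E^+\ :=\ \R[\ell][[G]]\ \subseteq\ E_{m+1,n+1}
\]
of well-based series over $G$ whose coefficients are polynomials in $\ell$. We have $\ell'\in E$, and $\Delta\ell=\log(\sigma\ell_n/\ell_n)$ is an infinitesimal element of $E$. So by strong linearity and Neumann's Lemma, $E^+$ is closed under $\partial$ and $\sigma$.

\begin{lemma}\label{lem:diff}
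Let $b_0,\dots,b_r\in E$ with $\max_j|b_j|\asymp1$, and put
\[
A\ :=\ \sum_{j\le r}b_j\sum_{k\le r+1}\frac{j^k}{k!}\,\partial^k.
\]
For each $g\preceq1$ in $E^+$ there is a $z\preceq x^{r+1}$ in $E^+$ with $Az=g$.
\end{lemma}

\begin{proof}
The derivation $\delta:=\ell_0\cdots\ell_n\,\partial$ is small on $E$, and $\delta\ell=1$. For $\fn\in G$, write the operator $y\mapsto A(\fn y)$ as $\sum_ka_{\fn,k}\delta^k$ with $a_{\fn,k}\in E$.

We claim that for $\fn=x^{r+1}$ some $a_{\fn,k}$ is $\succ1$. Suppose not, and put $L:=\sum_jb_j\sigma^j$. Since $\delta^k(x^i)\in x^i\R[\ell_1,\dots,\ell_n]$, we get $A(x^{r+1+i})\prec x^{i+1/2}$. Hence $L(x^{r+1+i})\prec x^{i+1/2}$ by \eqref{eq:taylor}. For $j\le r$, the Lagrange polynomial $\prod_{k\le r,\,k\ne j}(t-x-k)/(j-k)$ has the form $\sum_{i\le r}q_{ji}t^i$ with $q_{ji}\preceq x^{r-i}$. Therefore
\[
b_j(x+j)^{r+1}\ =\ \sum_{i\le r}q_{ji}\,L(x^{r+1+i})\ \prec\ x^{r+1/2}\qquad(j\le r),
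\]
contradicting $\max_j|b_j|\asymp1$. This proves the claim. In particular $A\ne0$.

Let $\fn^*\in G$ be the dominant monomial of $\max_k|a_{\fn,k}|$. By \cite[Lemma~4.5.1]{ADH} and the Equalizer Theorem \cite[Theorem~6.0.1]{ADH}, the map $\fn\mapsto\fn^*$ is a strictly increasing bijection of $G$. For $p\in\R[\ell]$ we have $A(p\fn)=\sum_ka_{\fn,k}\,d^kp/d\ell^k$. So $A$ maps series with $G$-support $\preceq\fn$ to series with $G$-support $\preceq\fn^*$. On leading coefficients it acts as a nonzero real polynomial in $d/d\ell$, and such an operator maps $\R[\ell]$ onto itself. We can therefore construct a solution $z\in E^+$ by transfinite recursion, with each new term cancelling the leading term of the remaining error. If $g\ne0$, the leading monomial $\fn\in G$ of $z$ satisfies $\fn^*\preceq1$. By the claim $\fn\prec x^{r+1}$, and so $z\prec x^{r+1}$.
\end{proof}

\noindent
Applying this to the coefficients of $y\mapsto L(\fm y)/|L|_\fm$ and using \eqref{eq:taylor}, we get:

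\begin{cor}\label{cor:approx}
Let $L=\sum_{j\le r}c_j\sigma^j\ne0$ with $c_j\in E$, let $\fm\in E^>$, and let $g\in E^+$ with $g\preceq|L|_\fm$. Then there is a $y\in E^+$ such that
\begin{equation}\label{eq:approx}
y\preceq x^{r+1}\fm,\qquad Ly-g\ \preceq\ x^{-1}|L|_\fm.
\end{equation}
\end{cor}

\section{The Moderate Part of a Discrete Hardy Field}\label{sec:mod}

\noindent
In this section $H\supseteq\R(x)$ is a discrete Hardy field and $s$ ranges over $\Z$.

\begin{lemma}\label{lem:growth}
Let $f\in H$ or $f\in\widehat H$. If $f\preceq x^s$, then $\Delta f\preceq x^{s-1}$. Moreover, $\Delta\xi\prec\xi$ for nonzero $\xi\in\widehat H$.
\end{lemma}

\begin{proof}
By density it is enough to consider elements of $H$. If $f\preceq x^s$, then $g:=x^{-s}f$ is bounded and monotone. So $\Delta g$ is summable, which in $H$ forces $\Delta g\prec1/x$. This gives the first claim. If $f$ and $1/f$ are both moderate, then the limit of $\sigma f/f$, which exists, must be $1$.
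\end{proof}

\noindent
A \emph{symbol} is a germ at $+\infty$ of a $C^\infty$-function $g$ such that for some $s$ we have $g^{(k)}=O(x^{s-k})$ for all $k$. Its restriction to $\N$ has a residue $\dot g\in\cM/\cN$. By Taylor's theorem, the residue of $g'$ is $\partial\dot g$, where
\[
\partial\ :=\ \log(1+\Delta)\ =\ \sum_{i\ge1}\frac{(-1)^{i-1}}{i}\,\Delta^i.
\]
This series converges on $\widehat H$ by Lemma~\ref{lem:growth}. So the symbols with residue in $\widehat H$ form a differential ring $\mathcal A$.

\begin{lemma}\label{lem:symbol}
The residue map $\mathcal A\to\widehat H$ is surjective; hence $\partial$ is a derivation on $\widehat H$. If $g\in\mathcal A$ and $\dot g\ne0$, then $g(t)\ne0$ for all large real $t$.
\end{lemma}

\begin{proof}
Take a real Schwartz function $\varphi$ whose Fourier transform is $1$ near $0$ and is supported in $(-\pi,\pi)$. By Poisson summation, $\sum_{\nu\in\Z}p(\nu)\varphi(t-\nu)=p(t)$ for every polynomial $p$. Let $f\preceq x^s$ represent an element of $\widehat H$, extend $f$ by zero to $\Z$, and put $g(t):=\sum_\nu f(\nu)\varphi(t-\nu)$.

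Fix $N$, and let $p_n$ be the polynomial of degree $<N$ that agrees with $f$ at $n,\dots,n+N-1$. Since $\Delta^Nf\preceq x^{s-N}$, Newton's interpolation formula gives
\[
f(\nu)-p_n(\nu)\ =\ O\big((1+|\nu-n|)^N\,n^{s-N}\big)\qquad\text{for }|\nu-n|\le n/2.
\]
For the other $\nu$ this difference is bounded by a fixed power of $|\nu-n|$. As all derivatives of $\varphi$ decay rapidly, for each $k$ we obtain
\[
g^{(k)}(t)\ =\ p_n^{(k)}(t)+O(n^{s-N})\qquad\text{for }t\in[n,n+1].
\]
Taking $N=k$ shows that $g$ is a symbol. Taking $k=0$ and $t=n$ shows that $\dot g=\dot f$.

Now let $g\in\mathcal A$ and $\dot g\ne0$. By Lemma~\ref{lem:growth} we have $\partial^k\dot g\prec\dot g$ for $k\ge1$. Taylor's formula of high enough order then gives $g(t)/g(n)\to1$, uniformly for $t\in[n,n+1]$.
\end{proof}

\noindent
We do not try to lift the differential field $\widehat H$ to a Hardy field. We lift only a dense subfield whose generators satisfy no differential relations.

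\begin{prop}\label{prop:interp}
There is a maximal Hardy field $M$ with $\dot H\subseteq\widehat M$.
\end{prop}

\begin{proof}
Let $\mathfrak c:=2^{\aleph_0}$. The differential field $\widehat H$ has cardinality $\mathfrak c$ and contains $\R[[x^{-1}]]$ with its usual derivation. Choose $\mathfrak c$ many series in $\R[[x^{-1}]]$ whose coefficients, taken together, are algebraically independent over $\Q$. These series are differentially independent over $\Q$: a relation among them would hold for all choices of coefficients, and would thus be trivial. So for each differential subfield $F$ of $\widehat H$ with $|F|<\mathfrak c$, some $\eta\in\R[[x^{-1}]]$ is differentially transcendental over $F$.

Enumerate $\widehat H\times\N$ as $(\zeta_\alpha,N_\alpha)_{\alpha<\mathfrak c}$. Recursively put $\xi_\alpha:=\zeta_\alpha+x^{-N_\alpha}\eta_\alpha$, where $\eta_\alpha\in\R[[x^{-1}]]$ is differentially transcendental over the differential field generated by $x$, $\zeta_\alpha$, and the earlier $\xi_\beta$. The $\xi_\alpha$ are dense in $\widehat H$ and differentially independent over $\Q$. Take $g_\alpha\in\mathcal A$ with residue $\xi_\alpha$. By Lemma~\ref{lem:symbol}, each nonzero differential polynomial over $\Q$ in the $g_\alpha$ is eventually nonvanishing. So the $g_\alpha$ generate a Hardy field, and any maximal Hardy field $M$ containing it has the required property.
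\end{proof}

\begin{lemma}\label{lem:reslin}
Let $M$ be a maximal Hardy field and $\kk:=\widehat M$. Then Corollary~\ref{cor:approx} holds with $\kk$ in place of both $E$ and $E^+$. Moreover, for each nonzero $L\in\kk[\sigma]$ there is an $N$ such that for all $s$ and all $g\preceq x^s$ in $\kk$, the equation $Ly=g$ has a solution $y\preceq x^{s+N}$ in $\kk$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:diff} holds with $\T$ in place of $E$ and $E^+$, and in this form it is a first-order statement. So it holds in $M$ by Fact~\ref{fact:ADH}. The first claim follows by \eqref{eq:taylor} and the density of $\dot M$ in $\kk$. For the second, iterate the first with $\fm$ running through decreasing powers of $x$, and use that $\kk$ is complete.
\end{proof}

\section{Solving Recurrences}\label{sec:rec}

\noindent
Let $M$ be a maximal Hardy field and $\kk:=\widehat M$. Until the proof of Theorem~B we fix an operator
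\[
L=\sum_{j\le r}c_j\sigma^j\qquad\text{with $c_j\in\cM$ and $\dot c_j\in\kk$, where not all $\dot c_j$ are zero,}
\]
and we choose sequences representing the $c_j$. For $s\in\Z$ and $n_0\ge1$, let $X_s=X_s(n_0)$ be the Hilbert space of real sequences $y$ on $\{n:n\ge n_0\}$ with $\|y\|_s^2:=\sum_nn^{2s}y(n)^2<\infty$.

\begin{prop}\label{prop:green}
There is an $N$ with the following property. For each $s\in\Z$ there is a real $C$ such that for all large $n_0$ some linear map $J\colon X_{s+N}\to X_s$ of norm $\le C$ satisfies $LJg=g$ for all $g\in X_{s+N}$.
\end{prop}

\begin{proof}
Let $w$ range over the finitely supported sequences on $\{n:n\ge n_0\}$, extended by zero, and let $(L^*w)(n):=\sum_jc_j(n-j)w(n-j)$. It is enough to prove
\begin{equation}\label{eq:apriori}
\|w\|_{-s-N}\ \le\ C\,\|L^*w\|_{-s}.
\end{equation}
Indeed, for $g\in X_{s+N}$ the functional $L^*w\mapsto\sum_ng(n)w(n)$ is then bounded, and we let $Jg\in X_s$ be its representative of least norm.

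Terms of $L$ with negligible coefficient can be absorbed in the left side of \eqref{eq:apriori} when $n_0$ is large. So we may assume $L=\sum_{j=r-d}^rc_j\sigma^j$ with $\dot c_{r-d}\ne0$. The case $d=0$ is clear. Let $d\ge1$, and let $W(n)$ be the column with entries $w(n),\dots,w(n+d-1)$. For $n\ge n_0-d$ we have
\[
W(n+1)=A(n)W(n)+F(n),\qquad|F(n)|\le n^{N_1}\,|(L^*w)(n+r)|.
\]
Here $A=O(x^{N_1})$ is a companion matrix whose residue $\dot A$ has entries in $\kk$, and $A$ and $N_1$ depend only on $L$.

The map $\Theta\mapsto\dot A^{\mathsf t}\sigma(\Theta)\dot A-\Theta$ on $d\times d$ matrices over $\kk$ is given by a square matrix $\Lambda$ over the Ore domain $\kk[\sigma]$. The constant term of $\Lambda$ is minus the identity. So $\Lambda$ is invertible over $\kk[[\sigma]]$, and hence over the skew field of fractions of $\kk[\sigma]$. Clearing denominators gives a matrix $\Lambda'$ over $\kk[\sigma]$ and a nonzero $\lambda\in\kk[\sigma]$ such that $\Lambda\Lambda'$ is $\lambda$ times the identity. Apply Lemma~\ref{lem:reslin} to $\lambda$. We obtain $N_2$ such that for every $t\in\Z$ the equation
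\[
\dot A^{\mathsf t}\sigma(\Theta)\dot A-\Theta\ =\ x^{-2t}I
\]
has a solution $\Theta=O(x^{N_2-2t})$ over $\kk$, which we may symmetrize. Represent it by a sequence of symmetric matrices $\Theta(n)$. Then $A(n)^{\mathsf t}\Theta(n+1)A(n)-\Theta(n)\ge\frac12n^{-2t}I$ for large $n$.

Put $q(n):=W(n)^{\mathsf t}\Theta(n)W(n)$ and $N_3:=N_1+N_2$. With constants $C_1,C_2$ independent of $w$ and $n_0$,
\begin{align*}
q(n+1)-q(n)\ &\ge\ \tfrac12n^{-2t}|W(n)|^2-C_1n^{N_3-2t}\big(|W(n)|\,|F(n)|+|F(n)|^2\big)\\
&\ge\ \tfrac14n^{-2t}|W(n)|^2-C_2n^{2N_3-2t}|F(n)|^2.
\end{align*}
Now $q(n)=0$ for $n=n_0-d$ and for all large $n$. Summing over $n\ge n_0-d$ gives \eqref{eq:apriori}, with $N:=N_1+N_3$ and $t:=s+N$.
\end{proof}

\noindent
If $c_r$ is signed, then the kernel of $L$ in $\cS$ has dimension at most $r$ over $\R$.

\begin{cor}\label{cor:nonlin}
Suppose $c_r$ is signed. Let $e\in\cN$, and let $Q\in\cM[Y_0,\dots,Y_r]$ have only terms of degree $\ge2$. Then $e+Lz+Q(z)=0$ for some $z\in\cN$.
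\end{cor}

\begin{proof}
Take $N$ as in Proposition~\ref{prop:green}, and $N_1$ such that the coefficients of $Q$ are $O(x^{N_1})$. Choose $s>N+N_1$ so large that every $h\preceq x^{-s}$ in $\ker L$ is negligible. This is possible since $\ker L$ has finite dimension. On a ball of fixed radius in $X_s$, the map $z\mapsto Q(z)\in X_{s+N}$ has Lipschitz constant $O(n_0^{N+N_1-s})$. Also $\|e\|_{s+N}\to0$ as $n_0\to\infty$. So for large $n_0$ the map $g\mapsto-e-Q(Jg)$ is a contraction of the unit ball of $X_{s+N}$. Its fixed point $g$ yields a solution $z:=Jg\in X_s$.

Suppose $z\in X_t$ with $t\ge s$. Then $Lz=-e-Q(z)\in X_{t+1+N}$. So after increasing $n_0$ we have $Lz=Lz_1$ with $z_1\in X_{t+1}$. Now $z-z_1\preceq x^{-s}$ lies in $\ker L$ and is thus negligible. Hence $z\in X_{t+1}$, and by induction $z\in\cN$.
\end{proof}

\begin{cor}\label{cor:dim}
Suppose $c_0$ and $c_r$ are signed, and let $\widetilde L=\sum_jc_j(1+\varepsilon_j)\sigma^j$ with $\varepsilon_j\in\cN$. Then the kernels of $L$ and $\widetilde L$ in $\cM$ have the same dimension.
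\end{cor}

\begin{proof}
For large $n_0$, each germ in either kernel extends uniquely to a solution on $\{n:n\ge n_0\}$. Choose $s\in\Z$ such that the moderate ones among these solutions lie in $X_s$. The norm of $D:=\widetilde L-L\colon X_s\to X_{s+N}$ tends to $0$ as $n_0\to\infty$. So for large $n_0$ the operator $1+JD$ is invertible on $X_s$, and $\widetilde L=L(1+JD)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $H$ be a maximal discrete Hardy field, and take $M$ as in Proposition~\ref{prop:interp}. Given $\xi\in\widehat M$, we show that $\xi\in\dot H$. Let $y_0\in\cM$ represent $\xi$. Dividing a nonzero polynomial $Q$ over $H$ by a coefficient of largest absolute value gives a polynomial $Q^\circ$ with a nonzero residue over $\dot H$. If this residue does not vanish at $\xi$, then $Q(y)$ is signed for all $y\in y_0+\cN$. So if $\xi$ is a zero of no nonzero difference polynomial over $\dot H$, then $y_0\in H$ by Lemma~\ref{lem:ext}(i).

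Otherwise take a nonzero $\dot P\in\dot H[Y_0,\dots,Y_r]$ with $\dot P(\xi)=0$, where first $r$ and then the degree in $Y_r$ is minimal. Lift it to a polynomial $P$ over $H\cap\cM$ with the same monomials. Then $P(y_0)\in\cN$ and $\dot P_r(\xi)\ne0$. Corollary~\ref{cor:nonlin}, applied to $P(y_0+Y)$, gives a zero $y\in y_0+\cN$ of $P$. By Lemma~\ref{lem:ext}(ii) we have $y\in H$.
\end{proof}

\noindent
By Theorem~B and Lemma~\ref{lem:reslin}, Corollary~\ref{cor:approx} holds with any maximal discrete Hardy field $H$ in place of both $E$ and $E^+$. To see this, pass to the residue of the operator $y\mapsto L(\fm y)/|L|_\fm$.

\section{A Hensel Property}\label{sec:hensel}

\noindent
Let $H$ be a maximal discrete Hardy field and $V:=H\cap\cM$. A \emph{ball} is a set $B=a+\fm V$ with $a\in H$ and $\fm\in H^>$; we then put $B^+:=a+\fm\cM\subseteq\cS$. A polynomial $P\in H[Y_0,\dots,Y_r]$ is \emph{stable on $B$} if $P(a)\ne0$ and all coefficients of $P(a+\fm Y)/P(a)-1$ are negligible. This does not depend on the choice of $a$ and $\fm$, and it is inherited by smaller balls. It implies that $P(y)\in P(a)(1+\cN)$ for all $y\in B^+$.

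\begin{lemma}\label{lem:chain}
Let $\mathcal B$ be a nonempty chain of balls. If some nonzero polynomial is stable on no member of $\mathcal B$, then $\bigcap\mathcal B\ne\emptyset$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal B$ has no smallest member. Choose such a polynomial $P\in H[Y_0,\dots,Y_r]$, minimizing first $r$, then the degree in $Y_r$, and then the total degree. Then $P$ involves $Y_r$. It also involves $Y_0$, since otherwise applying $\sigma^{-1}$ would lower $r$. After discarding some large balls we may assume that $\mathcal B$ has a largest member $B_0$, on which all nonzero $P_j$ are stable. Fix $a_0\in B_0$, and put $c_j:=P_j(a_0)$ and $L:=\sum_jc_j\sigma^j$. Then $c_0c_r\ne0$. Integration along a segment gives, for $y,z\in B_0^+$,
\begin{equation}\label{eq:mvt}
P(y)-P(z)\ =\ \sum_jc_j(1+\varepsilon_j)\,\sigma^j(y-z)\qquad\text{with }\varepsilon_j\in\cN.
\end{equation}

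Let $B=a+\fm V\in\mathcal B$. The nonconstant terms of $P(a+\fm Y)$ have their coefficients in $|L|_\fm V$, as one sees by differentiating. Since $P$ is not stable on $B$, also $P(a)\in|L|_\fm V$. This applies to the smaller members of $\mathcal B$ as well. So by choosing $a$ in one of them we arrange that $P(a)/|L|_\fm$ is negligible. Corollary~\ref{cor:nonlin}, applied to $P(a+\fm Y)/|L|_\fm$, now gives a zero $y_B\in B^+$ of $P$.

The dimension of $\ker L\cap\fm\cM$ is finite and does not increase as $B$ shrinks. So we can take $B_1=a_1+\fm_1V\in\mathcal B$ such that it is the same for all $B\subseteq B_1$ in $\mathcal B$. Let $B=a+\fm V$ be such a ball. By \eqref{eq:mvt}, $y_{B_1}-y_B$ lies in $\ker\widetilde L\cap\fm_1\cM$ for an operator $\widetilde L=\sum_jc_j(1+\varepsilon_j)\sigma^j$ with $\varepsilon_j\in\cN$. Apply Corollary~\ref{cor:dim} to $y\mapsto L(\fm y)/|L|_\fm$, and likewise with $\fm_1$. It shows that $\ker\widetilde L\cap\fm\cM$ and $\ker\widetilde L\cap\fm_1\cM$ have the same dimension, so they are equal. Hence $y_{B_1}\in B^+$.

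Thus $y:=y_{B_1}$ lies in $B^+$ for all $B\in\mathcal B$. Each nonzero $Q\in H[Y_0,\dots,Y_r]$ of lower degree in $Y_r$ than $P$ is stable on some member of $\mathcal B$, so $Q(y)$ is signed. By Lemma~\ref{lem:ext}(ii) we have $y\in H$, and so $y\in\bigcap\mathcal B$.
\end{proof}

\noindent
The explicit powers of $x$ in the next result make it a scheme of first-order sentences.

\begin{prop}\label{prop:hensel}
Let $K=\T$ or $K=H$. Then:
\begin{itemize}
\item[\rm(H)] Let $P\in K[Y_0,\dots,Y_r]$ and $c_j:=P_j(0)$. Suppose that $\max_j|c_j|\asymp1$, that $P(0)\preceq x^{-r-1}$, and that for each $j$ all coefficients of $P_j-c_j$ are $\preceq x^{-r-2}c_j$. Then $P$ has a zero $a\preceq1$ in $K$.
\end{itemize}
\end{prop}

\begin{proof}
If $K=\T$, take $E$ and $E^+$ as in Section~\ref{sec:lin}, with all coefficients of $P$ in $E$. If $K=H$, put $E=E^+:=H$. Let $L:=\sum_jc_j\sigma^j$. For $a\preceq1$ and $y\preceq\fm\preceq1$ we have
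\begin{equation}\label{eq:lin}
P(a+y)-P(a)-Ly\ \preceq\ x^{-r-2}|L|_\fm.
\end{equation}
Call $(a,\fm)\in E^+\times E^>$ \emph{good} if $a,\fm\preceq1$ and $P(a)\preceq x^{-r-1}|L|_\fm$. The pair $(0,1)$ is good. If $(a,\fm)$ is good, then \eqref{eq:approx} with $x^{-r-1}\fm$ in place of $\fm$ gives $y\preceq\fm$ in $E^+$ such that $Ly+P(a)\preceq x^{-r-2}|L|_\fm$. By \eqref{eq:lin}, the pair $(a+y,\fm/x)$ is good.

Suppose $P$ has no zero $a\preceq1$. We construct good pairs $(a_\rho,\fm_\rho)$ for all ordinals $\rho$, such that $\fm_{\rho+1}=\fm_\rho/x$ and
\[
\fm_{\rho'}\preceq\fm_\rho/x,\qquad a_{\rho'}-a_\rho\preceq\fm_\rho\qquad(\rho<\rho').
\]
This is absurd, since $E$ is a set. The successor step was given above. Let $\lambda$ be a limit ordinal, and let $\rho$ range over the ordinals below it. We claim that some $a\in E^+$ satisfies $a-a_\rho\preceq\fm_\rho$ for all $\rho$.

For $K=\T$, let $a$ have the same coefficient as $a_\rho$ at each monomial $\fn\in G$ with $\fn\succ\fm_\rho$, and no other terms. Then $a-a_{\rho+1}\prec x\fm_{\rho+1}=\fm_\rho$, as required. For $K=H$ and $\lambda=\rho+\omega$, the residues of the $(a_{\rho+k}-a_\rho)/\fm_\rho$ form a Cauchy sequence, and $\dot H$ is complete by Theorem~B. For $K=H$ and $\lambda$ a limit of limit ordinals, consider the balls $a_\rho+\fm_\rho V$. On none of them is $P$ stable, because some linear coefficient of $P(a_\rho+\fm_\rho Y)$ is $\asymp|L|_{\fm_\rho}$. Lemma~\ref{lem:chain} gives a point $a$ in all of them, and this $a$ works because $\fm_{\rho+\omega}/\fm_\rho$ is negligible. This proves the claim.

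By \eqref{eq:lin} we have $P(a)\preceq|L|_{\fm_\rho}$ for all $\rho$, and so $P(a)\preceq x^{-k}|L|_{\fm_\rho}$ for all $\rho$ and $k$. As $P(a)\ne0$, we can take $\fm_\lambda\in E^>$ with $x^{r+1}P(a)\preceq|L|_{\fm_\lambda}\preceq x^{r+2}P(a)$. With $a_\lambda:=a$ this completes the construction.
\end{proof}

\noindent
Applying (H) to $(L(\fm Y)-g)/|L|_\fm$ with $\fm$ large gives:

\begin{cor}\label{cor:surj}
For $K=\T$ and for $K=H$, every nonzero $L\in K[\sigma]$ maps $K$ onto $K$.
\end{cor}

\section{The Multiplicative Group}\label{sec:mult}

\noindent
In this section $K$ is $\T$ or a maximal discrete Hardy field $H$, and $U:=\log K^>$. So $U=\T$ in the first case and $U\subseteq\cS$ in the second. In both cases $U$ is an additive copy of $K^>$, and an ordered module over $R:=\Q[\sigma,\sigma^{-1}]$. We let $p$ range over the monic polynomials in $\Q[\sigma]$ with nonzero constant term.

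A \emph{mark} is a pair $\mu=(\beta,j)$, where $\beta\ge1$ is a real algebraic number. We order marks lexicographically and put $e_\mu:=x^j\beta^x$. Write $u\preceq\mu$ for $u\preceq e_\mu$, and $u\prec\mu$ for $u\prec e_\mu$. Write $u\succ\mu$ if $u\preceq\mu$ fails, and $u\asymp\mu$ if $u\preceq\mu$ holds and $u\prec\mu$ fails. Let $p_\beta$ be the minimal polynomial of $\beta$. With $m_p(\beta)$ the multiplicity of $\beta$ as a root of $p$, put
\[
Z(p):=\{(\beta,j):j<m_p(\beta)\},\qquad p^*(\beta,j):=\big(\beta,\ j+m_p(\beta)\big).
\]
We call $u$ \emph{$p$-reduced} if there is no $\mu\in Z(p)$ with $u\asymp\mu$. Finally, let $\cE$ be the ordered $R$-module $\bigoplus_\mu\R e_\mu$. The kernel of $p$ in $\cE$ is spanned by the $e_\mu$ with $\mu\in Z(p)$.

\begin{prop}\label{prop:module}
The module $U$ has the following properties.
\begin{enumerate}
\item[\rm(U1)] $pU=U$ for all $p$.
\item[\rm(U2)] There is a module morphism $\pi$ from the torsion submodule of $U$ to $\cE$ that maps $\ker p$ onto $\ker p$ for all $p$. If $\pi t=0$, then $t\prec(1,0)$. If $\pi t$ has leading term $ce_\mu$, then $t\asymp\mu$ and $t$ has the sign of $c$.
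\item[\rm(U3)] If $u\asymp\mu=(\beta,j)$, then $u-t\prec\mu$ for some $t\in U$ with $p_\beta^{j+1}t=0$.
\item[\rm(U4)] Let $u>0$ be $p$-reduced with $u\succ(1,0)$. Then $pu$ has sign $(-1)^k$, where $k$ is the number of $\mu\in Z(p)$ with $u\prec\mu$. For every mark $\mu$,
\[
pu\preceq\mu\ \Longleftrightarrow\ u\preceq p^*\mu,\qquad pu\prec\mu\ \Longleftrightarrow\ u\prec p^*\mu.
\]
\item[\rm(U5)] If $\beta>1$, then for each $j$ there is a $u$ with $u\succ(\beta,j)$ and $u\prec(\beta,j+1)$.
\end{enumerate}
\end{prop}

\noindent
Repeated use of (U3) gives:
\begin{equation}\label{eq:reduce}
\text{for all $u$ and $p$ there is a $t\in\ker p$ such that $u-t$ is $p$-reduced.}
\end{equation}
The proof of the proposition occupies the rest of this section.

\subsection*{Growth ratios}
For nonzero $u\in U$ the limit $\beta(u):=\lim\sigma u/u\in[0,\infty]$ exists. For $K=H$ this is because $(\sigma-c)u\in U$ is zero or signed for each $c\in\Q$. If $\beta(u)<\infty$ and $q$ is a real polynomial with $q(\beta(u))\ne0$, then $q(\sigma)u\sim q(\beta(u))u$. We shall often use the identity
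\begin{equation}\label{eq:conj}
\Delta^m(\beta^{-x}g)\ =\ \beta^{-x-m}(\sigma-\beta)^mg.
\end{equation}

\begin{lemma}\label{lem:limit}
For all $u\in U$ and all marks $\mu$, the quotient $u/e_\mu$ has a limit. Moreover, \textup{(U4)} holds.
\end{lemma}

\begin{proof}
First let $K=H$, $u\ne0$, and $\mu=(\beta,j)$. If $\beta(u)\ne\beta$, then $u/e_\mu$ tends to $0$ or $\pm\infty$. If $\beta(u)=\beta$, write $p_\beta^{j+1}=(\sigma-\beta)^{j+1}q$ and put $a:=\beta^{-x}qu\sim q(\beta)\beta^{-x}u$. By \eqref{eq:conj}, $\Delta^{j+1}a$ has constant sign. So $\Delta^ja$ has a limit, and by the Stolz--Ces\`aro theorem so does $a/x^j$.

Now let $u$ be as in (U4), and $\beta:=\beta(u)\ge1$. If $\beta=\infty$, then $pu\sim\sigma^du$ with $d=\deg p$. If $\beta<\infty$ and $p(\beta)\ne0$, then $pu\sim p(\beta)u$. In both cases (U4) is clear. So let $p=(\sigma-\beta)^mq$ with $m\ge1$ and $q(\beta)\ne0$, and put $a:=\beta^{-x}qu/q(\beta)\sim\beta^{-x}u$. Then
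\[
\Delta^ma\ =\ \beta^{-x-m}pu/q(\beta).
\]
This has constant sign, and hence so do all $\Delta^ia$ with $i\le m$. For $i<m$ we have $\lim\Delta^ia=i!\lim a/x^i$. As $u$ is $p$-reduced, there is an $i_0\le m$ such that this limit is $+\infty$ for $i<i_0$ and $0$ for $i_0\le i<m$. No $\Delta^ia$ with $i\le m$ is zero or exponentially small. Otherwise $a$ would be a polynomial of degree $<m$ up to an exponentially small error, which is incompatible with $\sigma a\sim a$ and $u$ being $p$-reduced.

It follows that $\Delta^{i_0}a>0$, and that from $i_0$ on the signs of the $\Delta^ia$ alternate. So $\Delta^ma$ has sign $(-1)^{m-i_0}$. The sign of $q(\beta)$ is given by the parity of the number of real roots $>\beta$ of $p$, counted with multiplicity. This proves the sign rule. Next, $\beta(pu)=\beta$, since $pu\preceq u$ and $\Delta^ma$ is not exponentially small. This gives the two equivalences for the marks $(\beta',j)$ with $\beta'\ne\beta$. For the marks $(\beta,j)$ use that $\lim\Delta^ma/x^j$ exists and equals $\frac{(j+m)!}{j!}\lim a/x^{j+m}$.

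For $K=\T$ all limits exist, and the same proof applies. In the last case we have $\log a\prec x$ and $a\not\asymp x^i$ for $i<m$. So $\Delta^ia\sim a^{(i)}$ and $\log|a^{(i)}|\prec x$ for $i\le m$, and l'H\^opital's rule in $\T$ replaces the Stolz--Ces\`aro theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:module} for $K=\T$]
Corollary~\ref{cor:surj} gives (U1). For real $\beta>0$ the kernel of $\sigma-\beta$ is $\R\beta^x$. A nonzero real polynomial $q$ without positive roots is injective on $\T$: if $0<\beta(u)<\infty$, then $qu\sim q(\beta(u))u$, and otherwise one term of $qu$ dominates the others. So the torsion submodule is spanned by the $x^j\beta^x$ with $\beta>0$ algebraic. Let $\pi$ delete the terms with $\beta<1$. Then (U2) and (U3) are clear. For (U5) take $u=x^{j+1/2}\beta^x$.
\end{proof}

\subsection*{Adjoining exponentials}
From now on $K=H$.

\begin{lemma}\label{lem:monomial}
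Let $z\in\cS$, and suppose every element of $(Rz+U)\setminus U$ tends to $\pm\infty$. Then $z\in U$.
\end{lemma}

\begin{proof}
The ring generated over $H$ by the $e^v$ with $v\in Rz$ is invariant under $\sigma^{\pm1}$. Its nonzero elements are sums $\sum_if_ie^{v_i}$ with $f_i\in H^\times$ and the $v_i$ in distinct cosets of $U$. One term of such a sum dominates the others, so the sum is signed. By maximality, $e^z\in H$.
\end{proof}

\noindent
Call $v\in\cS$ \emph{regular} if $v\to\pm\infty$ and $v/\rho^x$ has a limit for every real algebraic $\rho\ge1$. For irreducible $p$, let $\cK_p$ be the space of real linear recurrence sequences $\sum_\lambda c_\lambda\lambda^x$, where $\lambda$ ranges over the complex roots of $p$ outside $[1,\infty)$.

\begin{lemma}\label{lem:regular}
Let $p\ne\sigma-1$ be irreducible, and let $v\in\cS$ with $w:=pv\in U$. Then $v+\cK_p$ contains a regular germ or an element of $U$.
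\end{lemma}

\begin{proof}
It is enough to find a solution $v_0$ of $pv_0=w$ that is either a bounded element of $U$, or is regular with $v_0\not\asymp\rho^x$ for all real roots $\rho>1$ of $p$. Indeed, $v+\cK_p$ then contains $v_0+h$, where $h$ is a linear combination of these $\rho^x$. If $h\ne0$, then $v_0+h$ is asymptotic to $h$ or to a regular $v_0$. Let $d:=\deg p$.

\emph{Suppose $w$ is bounded.} If $w\preceq x^{-k}$, then $\Delta w\preceq x^{-k-1}$ by Lemma~\ref{lem:growth} applied to $e^w-1$. So $w-pw/p(1)\preceq x^{-k-1}$. Repeating this, we reduce to the case $w\preceq x^{-2d-3}$. Take $m\ge1$ with $mp=p_+-p_-$, where $p_+,p_-\in\N[\sigma]$ have no monomial in common. Write $y^{q}:=\prod_j\sigma^j(y)^{q_j}$ for $q=\sum_jq_j\sigma^j$. Then (H) applies to
\[
x^{d+2}\Big((1+x^{-d-2}Y)^{p_+}-e^{mw}(1+x^{-d-2}Y)^{p_-}\Big).
\]
It gives $y\sim1$ in $H$ with $p(\log y)=w$, and we take $v_0:=\log y$.

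\emph{Suppose $w$ is unbounded.} Then $w\to\pm\infty$ and $\beta:=\beta(w)\ge1$. For a sequence $g$, let $\Sigma g$ be $n\mapsto-\sum_{k\ge n}g(k)$ if this series converges absolutely, and $n\mapsto\sum_{k<n}g(k)$ otherwise. For a root $\lambda$ of $p$, put $I_\lambda g:=\lambda^{x-1}\Sigma(\lambda^{-x}g)$, so that $(\sigma-\lambda)I_\lambda g=g$. By partial fractions, $Ig:=\sum_\lambda I_\lambda g/p'(\lambda)$ is real for real $g$ and satisfies $pIg=g$. If $\beta<\infty$, then dominated convergence gives
\begin{equation}\label{eq:perron}
|\lambda|\ne\beta\ \text{ and }\ g/w\to c\in\R\quad\Longrightarrow\quad I_\lambda g/w\to c/(\beta-\lambda).
\end{equation}
There are four cases.

(a) Let $\beta=\infty$. Then $(Iw)(n)=\sum_{k<n}\kappa(n-1-k)w(k)$, where $\kappa(i)=\sum_\lambda\lambda^i/p'(\lambda)$. This grows at most exponentially, vanishes for $i<d-1$, and equals $1$ for $i=d-1$. So $v_0:=Iw\sim\sigma^{-d}w$ works.

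(b) Let $\beta$ be transcendental. Then no root of $p$ has modulus $\beta$. By \eqref{eq:perron} we have $v_0:=Iw\sim w/p(\beta)$, which works by Lemma~\ref{lem:limit}.

(c) Let $p(\beta)=0$, so $\beta>1$. Put $a:=\beta^{-x}w$ and $b:=\Sigma a$. Then $\Delta a\prec a\prec b$, and $b$ tends to $0$ or $\pm\infty$. If $|\zeta|=1$ and $\zeta\ne1$, then
\[
(\zeta-1)\zeta^xa\ =\ \Delta(\zeta^xa)-\zeta^{x+1}\Delta a,
\]
and summing gives $\Sigma(\zeta^xa)\prec b$. Together with \eqref{eq:perron} this shows that $I_\lambda w\prec\beta^xb$ for all $\lambda\ne\beta$. So $v_0:=Iw\sim\beta^{x-1}b/p'(\beta)$ works.

(d) Let $\beta$ be algebraic with $p(\beta)\ne0$. Take $q_1,q_2\in\Q[\sigma]$ with $1=q_1p+q_2p_\beta^2$, and put $g:=q_2p_\beta^2w\in U$. Then $g\prec w$. By \eqref{eq:conj} we have $\beta^{-x}g=\Delta a$ for a germ $a\prec\beta^{-x}w$, because $q_2p_\beta^2/(\sigma-\beta)$ still vanishes at $\beta$. As $g$ has constant sign, $a$ is monotone. Hence for $|\lambda|=\beta$ we get $I_\lambda g\preceq\beta^x\,\Sigma|\Delta a|\preceq\beta^xa\prec w$. With \eqref{eq:perron} this gives $Ig\prec w$. So $v_0:=q_1w+Ig\sim w/p(\beta)$ works.
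\end{proof}

\begin{lemma}\label{lem:solve}
If $p$ is irreducible, $u\in\cS$, and $pu\in U$, then $u\in U+\cK_p$.
\end{lemma}

\begin{proof}
For $p=\sigma-1$ this is Lemma~\ref{lem:sum}. Let $p\ne\sigma-1$, and suppose $u\notin U+\cK_p$. Put
\[
\mathcal V\ :=\ (Ru+U+\cK_p)\setminus(U+\cK_p).
\]
By Lemma~\ref{lem:regular}, for each $v\in\mathcal V$ the coset $v+\cK_p$ contains a regular germ. Choose a regular $z\in\mathcal V$ for which the number of roots $\lambda$ of $p$ with $|\lambda|^x\prec z$ is least. We show that each $v\in(Rz+U)\setminus U$ tends to $\pm\infty$. This contradicts Lemma~\ref{lem:monomial}.

Write $v=qz+w$ with $q\in R$ and $w\in U$. Then $q\notin pR$, and since $R/pR$ is a field, $v\in\mathcal V$. So $v=v_0+h$ with regular $v_0\in\mathcal V$ and $h\in\cK_p$. If $h\prec v_0$, we are done. Otherwise the largest modulus $\rho$ of a root occurring in $h$ satisfies $\rho\ge1$, and $v_0/\rho^x$ has a finite limit. By the choice of $z$, so has $z/\rho^x$, and hence so has $qz/\rho^x$. Also $w/\rho^x$ has a limit by Lemma~\ref{lem:limit}. So $h/\rho^x$ has a limit. But up to $o(1)$ it is a nonzero trigonometric sum without constant term, and such a sum has no limit.
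\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:module} for $K=H$]
Every equation $pu=w$ has a solution in $\cS$, so Lemma~\ref{lem:solve} gives (U1).

A torsion element $t\in U$ is an exponential polynomial $\sum_\lambda c_\lambda(x)\lambda^x$ with algebraic~$\lambda$. For any real exponential polynomial $t$ of this kind, let $\pi t\in\cE$ be the sum of its terms with $\lambda\in[1,\infty)$. Suppose $t\in U$ does not tend to $0$. Let $\rho\ge1$ be the largest modulus that occurs, and $j$ the largest degree of a $c_\lambda$ with $|\lambda|=\rho$. Then $t/e_{(\rho,j)}$ is a nonzero trigonometric sum up to $o(1)$, and it has a limit. So this sum is constant, and $t\sim\pi t$.

For (U2) it remains to find, for $c\in\R$ and $\mu=(\beta,j)$, an element $t\in U$ with $p_\beta^{j+1}t=0$ and $\pi t=ce_\mu$. We use induction on $j$. Since $p_\beta(ce_\mu)$ is a combination of the $e_{(\beta,i)}$ with $i<j$, there is an $h$ with $p_\beta^jh=0$, $\pi h=0$, and $p_\beta(ce_\mu)+h\in U$. Take an exponential polynomial $h_1$ with $p_\beta h_1=h$ and $\pi h_1=0$, and apply Lemma~\ref{lem:solve} to $ce_\mu+h_1$. This proves (U2). The element $t$ satisfies $t\sim ce_\mu$ if $c\ne0$, so (U3) follows by Lemma~\ref{lem:limit}.

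Suppose (U5) fails for some $\beta$ and $j$. By (U1), \eqref{eq:reduce}, and (U4) for $p_\beta$, it then fails for this $\beta$ and all $j$. Put $z:=x^{1/2}\beta^x$, so $z\notin U$. Let $p=(\sigma-\beta)^mq$ with $q(\beta)\ne0$. Then $pz\sim cx^{1/2-m}\beta^x$ with $c\ne0$. By Lemma~\ref{lem:monomial} we have a contradiction once we show that every $w\in U$ satisfies $w\succ pz$ or $w\prec pz$.

Write $w=pv$ with $p$-reduced $v\in U$. If $v\succ\beta^x$, then $v\succeq x^{\max(m,1)}\beta^x$, since (U5) fails. So $w\succ pz$ by (U4). Now let $v\preceq\beta^x$. We may assume $w\ne0$ and $\beta(w)=\beta$, as otherwise $w\prec pz$. Write $p_\beta=(\sigma-\beta)q_1$ and put $a:=\beta^{-x}q_1qv$. Then $a$ is bounded, $\Delta^ma\asymp\beta^{-x}w$, and $\Delta^{m+1}a$ has constant sign. So for $1\le i\le m$ the germ $\Delta^ia$ tends monotonically to $0$, and
\[
n\,|\Delta^ia(2n)|\ \le\ |\Delta^{i-1}a(2n)-\Delta^{i-1}a(n)|\qquad\text{for large $n$.}
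\]
By induction $\Delta^ia\preceq x^{-i}$. Hence $w\preceq x^{-m}\beta^x\prec pz$.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

\subsection*{The axioms}
Let $K$ be an ordered difference field with a distinguished element $x$. Let $C$ be its fixed field and $\cO$ the convex hull of $C$, and define $\preceq$ on $K$ by means of $\cO$. We write $U$ for $K^>$ in additive notation, with $\log\colon K^>\to U$ the identity map. Expand $K$ by predicates for $u\preceq\mu$ and $u\prec\mu$, and by function symbols for the coordinates of $\pi$ on each $\ker p$. Let $\mathsf T$ be the theory with the following axioms.
\begin{enumerate}
\item $K$ is real closed, $\sigma x=x+1$, and $x>C$.
\item For each $N\ge1$, the difference ring $\cO_N(K):=\cO/x^{-N}\cO$, with a name for $x^{-1}$, is elementarily equivalent to $\cO_N(\T)$.
\item (H) holds.
\item The predicates define convex submodules of $U$. Moreover, $u\prec\mu$ implies $u\preceq\mu$, which implies $u\prec\nu$ for $\nu>\mu$. For $f>0$ we have $\log f\preceq(1,0)$ iff $f\asymp1$. Also $\log x\prec(1,1)$.
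\item (U1)--(U5) hold, with $C$ in place of $\R$ in the definition of $\cE$.
\end{enumerate}

\begin{lemma}\label{lem:models}
The field $\T$ and every maximal discrete Hardy field $H$ expand to models of $\mathsf T$. Moreover, $\cO_N(H)\equiv\cO_N(\T)$ with names for $x^{-1}$ and all real numbers.
\end{lemma}

\begin{proof}
In view of Propositions~\ref{prop:hensel} and~\ref{prop:module}, only the last claim needs proof. Take $M$ as in Theorem~B. Then $\cO_N(H)$ is the ring of bounded elements of $M$ modulo $x^{-N}$, with $\sigma$ acting as $\sum_{k<N}\partial^k/k!$. By \eqref{eq:taylor} the same description yields $\cO_N(\T)$ from the differential field $\T$. Now use Fact~\ref{fact:ADH}.
\end{proof}

\begin{prop}\label{prop:complete}
Let $K$ and $\widetilde K$ be models of $\mathsf T$, and let $F$ be a common subfield of their fixed fields. Suppose $\cO_N(K)\equiv\cO_N(\widetilde K)$ with names for $x^{-1}$ and the elements of $F$, for all $N\ge1$. Then $K\equiv\widetilde K$ as ordered difference fields with names for the elements of $F(x)$.
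\end{prop}

\noindent
We prove this in the next three subsections. A tilde indicates the object attached to $\widetilde K$. Passing to elementary extensions, we arrange that $K$ and $\widetilde K$ are special of the same large cardinality of uncountable cofinality; see \cite[Section~10.4]{Ho}. They are then $\aleph_1$-saturated, their fixed fields are isomorphic, and the inverse systems $(\cO_N(K))_N$ and $(\cO_N(\widetilde K))_N$ are isomorphic over $F$ and $x^{-1}$.

\subsection*{Coarsening}
Equip $K$ with the valuation ring $V:=\bigcup_Nx^N\cO$, whose maximal ideal is $\fv=\bigcap_Nx^{-N}\cO$. By saturation, $\cO/\fv$ is the inverse limit of the $\cO_N(K)$, and $\kk:=V/\fv$ is its fraction field. So we have an isomorphism $\kk\to\widetilde\kk$ of difference fields over $F(x)$. It preserves the ordering, since $\kk$ is real closed. As $\sigma x=x+1$, the automorphism $\sigma$ has infinite order on $\kk$.

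Condition (V) holds in $K$. Indeed, let $P$ be as in (V) and put $c:=\max_j|c_j|\in V^\times$. For large $k$ the polynomial $P(x^kY)/(cx^k)$ satisfies the hypotheses of (H), so $P$ has a zero in $x^k\cO\subseteq V$. The same is true for $\widetilde K$.

By Fact~\ref{fact:DO} it remains to compare the $\RV$-structures over $F(x)$. We have $\RV=\{\pm1\}\times A$, where $A:=K^>/(1+\fv)$. We write $A$ additively. It is an ordered $R$-module with convex submodule $\kk^>$. The $\RV$-structure is determined by this ordered module together with the field structure of $\kk$.

\subsection*{The polynomial part}
Let $U_\pol$ be the convex submodule of all $u\in U$ such that $u\preceq(1,j)$ for some $j$. Let $A_\pol\supseteq\kk^>$ be its image in $A$. By (U1), \eqref{eq:reduce}, and (U4), the module $U_\pol$ is divisible, and hence so is $A_\pol$.

Property (U4) for $p=\Delta$ has two consequences. First, each $a\in A_\pol$ satisfies $\Delta^ka\in\kk^>$ for some $k$. Second, $\Delta u>0$ whenever $u>0$ and $u\succ(1,0)$. Apply the latter to $u-w-\log x$, where $u$ represents $a$ and $w$ represents an element of $\kk^>$. Since $\Delta\log x$ has positive image in $A$, we obtain for $a\in A$:
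\begin{equation}\label{eq:H}
a>\kk^>\quad\Longrightarrow\quad\Delta a>\Delta(\kk^>).
\end{equation}
In particular $\Delta a\ne0$ for $a\notin\kk^>$. So every nonzero submodule of $A_\pol$ has nonzero intersection with $\kk^>$. Since $R$ is a principal ideal domain, $A_\pol$ is an injective hull of $\kk^>$. Therefore our isomorphism $\kk^>\to\widetilde\kk{}^>$ extends to a module isomorphism $A_\pol\to\widetilde A_\pol$. By \eqref{eq:H} and induction on $k$, it preserves the ordering of $\{a:\Delta^ka\in\kk^>\}$ for each $k$, and thus that of $A_\pol$.

Put $B:=A/A_\pol=U/U_\pol$. As $A_\pol$ is injective and convex, $A$ is isomorphic to the lexicographic product $B\times A_\pol$. A back-and-forth system between the ordered modules $B$ and $\widetilde B$, combined with the isomorphism $A_\pol\to\widetilde A_\pol$, gives a back-and-forth system between the $\RV$-structures over $F(x)$. It remains to construct the former.

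\subsection*{The quotient}
In $B$ we use only the marks $(\beta,j)$ with $\beta>1$. The \emph{position} of $b\in B$ consists of its sign and the truth values of all $b\preceq\mu$ and $b\prec\mu$. By (U4), if $b\ne0$ is $p$-reduced, then the position of $pb$ is determined by $p$ and the position of $b$. Each single datum about $pb$ depends on only finitely many data about $b$, and the rule is the same in $B$ and $\widetilde B$.

Since $U_\pol$ is divisible, the torsion submodule $B_t$ of $B$ is the image of that of $U$. By (U2), the map $\pi$ identifies $B_t$ with the quotient of $\cE$ by $\bigoplus_jCe_{(1,j)}$. Hence $B_t$ is divisible, and an isomorphism $C\to\widetilde C$ induces a position preserving isomorphism $\theta\colon B_t\to\widetilde B_t$.

Let $\mathcal I$ be the set of position preserving isomorphisms $\phi\colon D\to\widetilde D$ extending $\theta$, where $D\subseteq B$ and $\widetilde D\subseteq\widetilde B$ are divisible submodules and $D/B_t$ is countable. Then $\theta\in\mathcal I$. By symmetry, the next lemma finishes the proof of Proposition~\ref{prop:complete}.

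\begin{lemma}
If $\phi\in\mathcal I$ and $b\in B$, then $\phi$ has an extension in $\mathcal I$ defined at $b$.
\end{lemma}

\begin{proof}
We have $B=D\oplus B'$, where $B'$ is torsion-free and divisible, and so is a vector space over $\Q(\sigma)$. We may assume $0\ne b\in B'$. Put $W:=\Q(\sigma)b$. Using \eqref{eq:reduce}, choose a countable submodule $D^0\subseteq D$ with $D^0+B_t=D$ and with the following property: for all $a\in D^0+W$ and all $p$, there is a $t\in D^0\cap\ker p$ such that $a-t$ is $p$-reduced.

We claim that there is an $R$-linear map $\psi\colon W\to\widetilde B$ such that $\phi+\psi$ preserves positions on $D^0+W$. Write $W=\bigcup_kRb_k$ with $b_k=q_kb_{k+1}$ and $q_k\in R$. We look for lifts $u_k\in\widetilde U$ of the $\psi(b_k)$ with $u_k=q_ku_{k+1}$. The requirements on the $u_k$ form a countable set of formulas, where being nonzero in $\widetilde B$ is expressed by the conditions $u\succ(1,j)$. By saturation it suffices to satisfy finitely many of them.

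These concern the positions of finitely many elements $p_ic+d_i$, where $c=b_k$ for a single $k$ and $d_i\in D$. (Multiplication by a unit of $R$ affects positions in an obvious way.) By divisibility of $D$ and \eqref{eq:reduce}, we can write $p_ic+d_i=p_i(c+d_i')$ with $d_i'\in D$ and $c+d_i'$ $p_i$-reduced. So it is enough to find $\widetilde c\in\widetilde B$ such that each $\widetilde c+\phi(d_i')$ has the same sign as $c+d_i'$, and the same position with respect to a given finite set of marks containing the relevant members of the $Z(p_i)$.

By (U2) and (U5), the convex subgroups attached to these marks form a strictly increasing chain of nonzero proper subspaces, in $B$ as well as in $\widetilde B$. The theory of ordered $\Q$-vector spaces with such a chain of convex subspaces, of given finite length, has quantifier elimination. Since $\phi$ preserves quantifier-free formulas in that language, $\widetilde c$ exists. This proves the claim.

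Now let $a\in D^0+W$ with $a\notin D$, and let $t\in B_t$, say $pt=0$. Moving an element of $D^0\cap\ker p$ from $a$ to $t$, we arrange that $a$ is $p$-reduced. If $t\ne0$, then $t\asymp\mu$ for some $\mu\in Z(p)$. So $a+t$ has the position of $t$ if $a\prec\mu$, and otherwise $a\succ\mu$ and $a+t$ has the position of $a$. The same holds for the images in $\widetilde B$. Hence $\phi+\psi$ preserves positions on all of $D\oplus W$. In particular it is injective, and it belongs to $\mathcal I$.
\end{proof}

\subsection*{Conclusion}
Theorem~A follows from Lemma~\ref{lem:models} and Proposition~\ref{prop:complete} with $F=\R$.

\begin{proof}[Proof of Corollary C]
In $\T$ and in a maximal discrete Hardy field, the relations $\preceq$ and $\prec$ are defined in the same way from the ordering and the fixed field. So solvability of a system is a first-order sentence over $\R(x)$. A non-oscillating solution lies in a maximal discrete Hardy field, and so (ii)$\,\Rightarrow\,$(i) by Theorem~A. If (i) holds, then by Theorem~A every maximal discrete Hardy field contains a solution, which gives (iii). The implication (iii)$\,\Rightarrow\,$(ii) is clear.
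\end{proof}

\begin{proof}[Proof of Corollary D]
The solutions of $y'=1$ in $\T$ are conjugate under translations. So by Fact~\ref{fact:ADH} the differential field $\T$ with a name for $x$ has a decidable theory. The rings $\cO_N(\T)$ are interpreted in it, effectively in $N$. Hence $\mathsf T$ is recursively axiomatized. By Proposition~\ref{prop:complete} with $F=\Q$, it decides every sentence in the language of ordered difference fields with a name for $x$. A search for proofs from $\mathsf T$ therefore determines whether a given system over $\Q(x)$ is solvable in $\T$. Now use Corollary~C.
\end{proof}

\end{document}
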